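\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathfrak A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\proof}{\par\medskip\noindent Proof:\ }
\newcommand{\qed}{\hfill$\square$\par}

\title{Moffatt eddies for the Navier--Stokes equations\\ and quasianalyticity at corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study steady solutions of the Navier--Stokes equations near a corner of a no-slip boundary. We prove that a nonzero solution cannot vanish to infinite order at a semianalytic plane corner, at a conical point, or at an edge or vertex of a curvilinear polyhedron. The same holds for the Lam\'e system. The proof continues a flat solution to the Riemann surface of the logarithm, as Kaiser did for the Riemann map, with rotations of rays in place of reflections. It follows that every nonzero steady plane flow, at every Reynolds number, has an infinite sequence of counter-rotating eddies in each semianalytic corner of angle less than $146.3^\circ$, as Moffatt predicted in 1964.
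\end{abstract}

\section*{Introduction}

Viscous fluid mechanics owes to Moffatt \cite{Mo} the following prediction.

\head{Moffatt's eddies.} {\it Near a corner where two fixed walls meet at an angle below about $146.3^\circ$, a steady plane flow breaks up into an infinite sequence of eddies, however the flow is driven.}

\medskip\noindent
The critical angle is the number $\alpha_*\in(0,\pi)$ with
$$\frac{\sin\alpha_*}{\alpha_*}=\max_{x\ge\pi}\frac{|\sin x|}{x}.$$
Moffatt's argument concerns the homogeneous solutions $r^\lambda v(\theta)$ of the linear Stokes system in a straight wedge. Their exponents are non-real below the critical angle, a phenomenon found by Dean and Montagnon \cite{DM}. For the Navier--Stokes equations there is ample numerical evidence, but whether the sequence is infinite has remained under dispute (see \cite{KBP} and the recent account in \cite{BBK}).

The mathematical obstacle is easy to name. By Kondrat'ev's method \cite{Kon}, a solution either has a leading term of Moffatt's type or is {\it flat}, that is, it vanishes to infinite order at the vertex. Asymptotic analysis says nothing about a flat solution. So one has to decide whether a nonzero flow can be flat at a corner.

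Coffman \cite{Co} proved that clamped plate eigenfunctions oscillate at a right angle. Flat solutions, under the name of strong zeros, were excluded for the biharmonic operator by Kozlov, Kondrat'ev and Maz'ya \cite{KKM}; see \cite{OP} for an application to Stokes eigenfunctions. Kozlov \cite{Koz} excluded them in a plane angle for boundary problems with constant coefficients whose principal part is a power of a second order operator. These results concern linear equations and straight walls. At interior points, strong unique continuation for the Stokes and Lam\'e systems is known from Carleman estimates \cite{Re,LNUW}. We know of no earlier result for the nonlinear equations at a corner, for these systems at a curved corner, or for them at a polyhedral vertex. We prove Moffatt's prediction for all steady flows.

\head{Theorem A.} {\it Let $\Omega\subset\R^2$ be a domain bounded near $0$ by two semianalytic arcs which meet at an interior angle $\alpha\in(0,\alpha_*)$. Let $u\not\equiv0$ be a steady Navier--Stokes flow in $\Omega$ which has finite Dirichlet integral near $0$ and vanishes on the two arcs. Then $u$ has an infinite sequence of disjoint eddies, bounded by closed streamlines, which converge to $0$ and rotate in alternating directions. Their distances from $0$ and their intensities decrease geometrically.}

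\medskip\noindent
There is no smallness assumption and no condition on the rest of the boundary.

The idea of the proof comes from Kaiser's work \cite{Ka} on the Riemann map at a semianalytic corner. By iterating the Schwarz reflection, he continues the map to a large domain on the Riemann surface of the logarithm. There Ilyashenko's Phragm\'en--Lindel\"of argument \cite{Il} shows that a flat function is zero. We follow this plan in the variable $s=-\log r$, with two changes.

First, no reflection principle is available. We instead turn the ray in the $s$-plane along which the equations are solved. Each step turns it by a fixed small angle, and finitely many steps give a sector of any prescribed opening less than $\pi$. This works at polyhedral vertices too, because the model problem at an edge is invariant under dilations.

Second, such sectors are smaller than the quadratic domains of \cite{Il,Ka}. We make up for this by showing that a flat solution decays like $\exp(-cs^{8/7})$. The outcome is the following theorem. The analytic vertices in it include semianalytic plane corners with angle in $(0,2\pi)$, conical points, and the edge points and vertices of curvilinear polyhedra.

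\head{Theorem B.} {\it Let $\Omega\subset\R^n$, $n\in\{2,3\}$, be a domain with an analytic vertex at $0$. Let $u$ solve the steady Navier--Stokes equations or the Lam\'e system in $\Omega$. Assume that near $0$ it has finite Dirichlet integral and vanishes on $\partial\Omega$. If
$$\int_{\Omega\cap B(0,r)}|u|^2=O(r^N)\quad(r\to0)\quad\text{for every }N,$$
then $u\equiv0$.}

\medskip\noindent
Several further ideas are borrowed. Complex dilations go back to Aguilar and Combes \cite{AC}. Proving analyticity through a parameter in a change of variables is Angenent's device \cite{An}. Ellipticity with a parameter is due to Agranovich and Vishik \cite{AV}. For linear equations, the combination of resolvent bounds on rays with a bound of finite order appears in Agmon and Nirenberg \cite{AN}. We do not treat unsteady flows, cusps, or walls that are merely smooth.

The preliminaries collect the classical facts that we need. Section 1 defines analytic vertices and writes the equations in the variable $s$. Section 2 contains the continuation and the proof of Theorem B. In Section 3 we deduce Theorem A.

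\head{Notation.} Function spaces are complex, while the products $\cdot$ and $:$ and all dualities are bilinear. We put $S_\beta=\{z\in\C: |\arg z|\le\beta\}\cup\{0\}$. The letters $c,C$ denote positive constants. Throughout, $n\in\{2,3\}$ and we consider the system
\begin{equation}\label{NS}
-\Delta u+\varrho\dv(u\otimes u)+\nabla p=M(x)u,\qquad \dv u+\varepsilon p=0 .
\end{equation}
Here $\varrho\in\R$, $\varepsilon\ge0$, and $M$ is a real matrix function, analytic on a neighbourhood of $\Omega\cup\{0\}$. For $\varepsilon=0$, $M=0$ these are the Navier--Stokes equations with Reynolds number $\varrho$. For $\varrho=0$, $\varepsilon>0$ this is the Lam\'e system.

\section*{Preliminaries}

\noindent a) {\bf The Stokes system}

\medskip\noindent
(P1) On a bounded Lipschitz domain, every $g\in L^2$ of mean zero is the divergence of a field $v\in H^1_0$ with $\|v\|_{H^1}\le C\|g\|_{L^2}$ \cite[Chapter III]{Ga}.

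\smallskip\noindent
(P2) Weak solutions $(u,p)\in H^1_{\rm loc}\times L^2_{\rm loc}$ of \eqref{NS} are real analytic in $\Omega$. Smoothness follows from the usual bootstrap, since $n\le3$, and analyticity from \cite{Mor}.

\bigskip\noindent b) {\bf Holomorphic operator functions}

\medskip\noindent
(P3) Let $T(\lambda)$ be a holomorphic family of operators between Hilbert spaces on a connected open set. Suppose that each has closed range and finite-dimensional kernel, and that one is invertible. Then $T(\lambda)^{-1}$ is meromorphic. This is the constancy of the index together with the analytic Fredholm theorem \cite{Kat}.

\smallskip\noindent
(P4) For an operator $\mathcal C$ in the Schatten class $\mathfrak S_3$, the regularized determinant $d=\det_3(I+\mathcal C)$ is holomorphic in $\mathcal C$. It is nonzero exactly when $I+\mathcal C$ is invertible, and then
$$|d|+\|d\,(I+\mathcal C)^{-1}\|\le\exp\big(C(1+\|\mathcal C\|_{\mathfrak S_3}^3)\big)$$
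\cite[XI.9]{DS}.

\smallskip\noindent
(P5) Let $d\not\equiv0$ be entire of order at most $6$, and let $\lambda_j$ be its zeros of modulus greater than $1$. Then $\sum|\lambda_j|^{-7}<\infty$, and $|d(\lambda)|\ge\exp(-|\lambda|^{13/2})$ for all large $\lambda$ outside the discs $|\lambda-\lambda_j|\le|\lambda_j|^{-7}$ \cite[\S8.7]{Ti}.

\bigskip\noindent c) {\bf Quasianalyticity in sectors}

\medskip\noindent
The next lemma is a form of the classical principle used in \cite{Il,Ka}.

\head{Lemma P.} {\it Let $0<\beta\le\pi/2$. Let $f$, with values in a Hilbert space, be holomorphic near $S_\beta$ and bounded on $S_\beta$. Put $I(t)=\int_t^\infty\|f\|^2$.

\noindent a) If $I(t)=O(e^{-Nt})$ for all $N$, then $f(z)=O(e^{-N|z|})$ on $S_{\beta'}$ for all $N$ and all $\beta'<\beta$.

\noindent b) If $I(t)\le C\exp(-ct^\rho)$ with $\rho>\pi/(2\beta)$, then $f=0$.}

\proof By Cauchy's estimate, $f$ is Lipschitz on $[1,\infty)$. Hence $\|f(t)\|^3\le CI(t)$ there.

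a) The function $f(z)\exp(iNe^{-i\beta}z)$ has exponential growth in $0\le\arg z\le\beta$ and is bounded on both edges. By Phragm\'en--Lindel\"of it is bounded. Thus $\|f(z)\|\le C_N\exp(-N|z|\sin(\beta-\arg z))$. The lower half is symmetric.

b) The function $g(w)=f(w^{2\beta/\pi})$ is bounded in the right half-plane and is $O(e^{-Nw})$ on $\R_+$ for every $N$. Phragm\'en--Lindel\"of, applied in the two quadrants and then in the half-plane, gives $\|g(w)e^{Nw}\|\le\sup\|g\|$. Let $N\to\infty$. \qed

\section*{1. Domains with an analytic vertex}

\noindent{\bf Definition 1.1.} A {\it model cone} in $\R^{n-1}$ is the whole space, a half-space or, if $n=3$, an angle with opening in $(0,2\pi)$. A domain $\omega\subset S^{n-1}$ with $\partial\omega\ne\emptyset$ is {\it polygonal} if near each $\theta_0\in\overline\omega$ there is a $C^1$ chart, with isometric differential at $\theta_0$, which sends $\theta_0$ to $0$ and $\omega$ locally onto a model cone. We write $K=\{r\theta:r>0,\ \theta\in\omega\}$.

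\medskip\noindent
For $n=2$ these domains are the arcs of length less than $2\pi$. For $n=3$ they include simple spherical polygons, lunes and $C^1$ domains.

\head{Definition 1.2.} A domain $\Omega\subset\R^n$ has an {\it analytic vertex} at $0$ if there are a polygonal $\omega$, numbers $s_0\ge0$ and $\kappa\in(0,\frac12]$, and a holomorphic map $h:\{\Re s>s_0\}\to W^{1,\infty}(\omega)^n$ with the following properties.
\begin{itemize}
\item[a)] $h(s)$ is real for real $s$, and $\|h(s)\|\le Ce^{-\kappa\Re s}$.
\item[b)] For all large $s_1$, the map $\Phi(s,\theta)=e^{-s}(\theta+h(s,\theta))$ takes $(s_1,\infty)\times\omega$ onto the intersection of $\Omega$ with a neighbourhood of $0$, and takes $(s_1,\infty)\times\partial\omega$ into $\partial\Omega$.
\end{itemize}

\noindent
The map $r\theta\mapsto\Phi(-\log r,\theta)$ differs from the identity by a map with Lipschitz constant $O(r^\kappa)$. So it is bi-Lipschitz near $0$. We increase $s_0$ whenever convenient.

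\head{Example 1.3.}
\begin{itemize}
\item[a)] Let $\Omega\subset\R^2$ lie between two semianalytic arcs which meet at an angle $\alpha\in(0,2\pi)$. After a rotation, the arcs have polar angles $a_1(r)$ and $\alpha+a_2(r)$, where $a_1,a_2$ are convergent Puiseux series vanishing at $0$ (see \cite{vdD}). Identify $\omega$ with $(0,\alpha)$. Let $\Phi(s,\theta)$ be the point with radius $r=e^{-s}$ and polar angle $\theta+(1-\theta/\alpha)a_1(r)+(\theta/\alpha)a_2(r)$. This shows that $0$ is an analytic vertex.
\item[b)] The image of $K$ under an analytic diffeomorphism tangent to the identity at $0$ has an analytic vertex.
\item[c)] Let $\Omega\subset\R^3$ be bounded near $0$ by a cycle of faces. Suppose that each face is a piece of a nonsingular analytic surface between two semianalytic edges. Suppose also that the tangent cones of the faces are sectors with opening in $(0,2\pi)$ which together bound the tangent cone $K$ of $\Omega$, with $\omega$ a simple spherical polygon. On each face use as coordinates $r=|x|$ and the polar angle in the tangent plane, and interpolate as in a). This defines $h$ on $\partial\omega$; the definitions agree on each edge because it is parametrized by $r$. Extend $h$ to $S^2$ by Whitney's linear extension operator for Lipschitz functions. The resulting perturbation of the identity maps $\partial K$ onto $\partial\Omega$ near $0$, and hence $K$ onto $\Omega$.
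\end{itemize}

\noindent
From now on $\Omega$ has an analytic vertex at $0$. A {\it solution} is a real weak solution of \eqref{NS} in $\Omega$ such that, near $0$, we have $u\in H^1$, $p\in L^2$ and $u=0$ on $\partial\Omega$. (As $\Omega$ is Lipschitz near $0$, the condition on $p$ follows from the others by (P1).)

\head{Definition 1.4.} Let $X=H^1_0(\omega)^n\times L^2(\omega)$. For a function $U=(u,q)$ of a real variable $t$ with values in $X$, and for $a\in\C\setminus\{0\}$, put
$$D_aU=(u,\ a^{-1}\partial_tu,\ \nabla_\theta u,\ q),\qquad D=D_1 .$$
Let $Y_\sigma$ be the space of such functions on $\R$ with finite norm $\|e^{\sigma t}DU\|_{L^2(\R\times\omega)}$, and let $Z_\sigma$ be the dual of $Y_{-\sigma}$.

\medskip\noindent
Since $n\le3$, Sobolev's inequality gives
\begin{equation}\label{Sob}
\|e^{\sigma t}u\|_{L^4(\R\times\omega)}\le C(1+|\sigma|)\|U\|_{Y_\sigma}.
\end{equation}
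To a solution we attach $U=(u\circ\Phi,\ e^{-s}p\circ\Phi)$, and we denote its components by $(u,q)$ again. By Poincar\'e's inequality on $\omega$,
\begin{equation}\label{start}
e^{-(n-2)s/2}DU\in L^2((s_0,\infty)\times\omega).
\end{equation}

\head{Lemma 1.5.} {\it For all $V\in Y_0$ with compact support in $(s_0,\infty)$,
\begin{equation}\label{cyl}
\iint\big(A\,DU+B(s)DU+Q(s)(u,u)\big)\cdot DV\,d\theta\,ds=0 .
\end{equation}
Here $A$ is a bounded matrix function of $\theta$ alone. The matrix $B(s)$ and the bilinear map $Q(s)$ are holomorphic in $\Re s>s_0$ with coefficients in $L^\infty(\omega)$, and
$$\|B(s)\|\le Ce^{-\kappa\Re s},\qquad \|Q(s)\|\le Ce^{-\Re s}.$$
The part with $A$ is the system \eqref{NS} in $K$ with $\varrho=0$ and $M=0$. It sends $e^{-\lambda s}U$, for $U=(u,q)\in X$, to $e^{-\lambda s}\A(\lambda)U$, where $\A(\lambda):X\to X'$ is given by
\begin{equation}\label{pen}
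\langle\A(\lambda)U,(v,\tilde q)\rangle=\int_\omega d_\lambda u:d_{2-n-\lambda}v-q\operatorname{tr}d_{2-n-\lambda}v-\tilde q\operatorname{tr}d_\lambda u-\varepsilon q\tilde q
\end{equation}
and $d_\lambda u=\nabla_\theta u+\lambda\,u\otimes\theta$.}

\proof In the coordinates $\Phi$ we have
$$\nabla_x=e^s(I+H)(-\theta\partial_s+\nabla_\theta),\qquad dx=e^{-ns}(1+j)\,ds\,d\theta .$$
Here $H$ and $j$ are rational in $\theta$, $h$ and the first derivatives of $h$, and they vanish for $h=0$. So they are holomorphic and $O(e^{-\kappa\Re s})$ for large $\Re s$. Test the two equations in \eqref{NS} with $e^{(n-2)s}v$ and $-e^{(n-1)s}\tilde q$. The powers of $e^s$ cancel in the Stokes terms, which give \eqref{pen} when $h=0$. The quadratic term keeps a factor $e^{-s}$ and the term with $M$ keeps a factor $e^{-2s}$. Finally, $M\circ\Phi$ is holomorphic and bounded for large $\Re s$. \qed

\section*{2. Continuation to the Riemann surface of the logarithm and quasianalyticity}

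We first study the pencil $\A$, then continue flat solutions, and finally estimate their decay.

Let $G\subset\R^{n-1}$ be a model cone, with variable $y$. Put $\nabla_\zeta=(\zeta,\nabla_y)$ and $X(G)=H^1_0(G)^n\times L^2(G)$. Define $T_G(\zeta):X(G)\to X(G)'$ by
$$\langle T_G(\zeta)U,(v,\tilde q)\rangle=\int_G\nabla_\zeta u:\nabla_{-\zeta}v-q\,\nabla_{-\zeta}\cdot v-\tilde q\,\nabla_\zeta\cdot u-\varepsilon q\tilde q .$$
Thus $T_G(\zeta)U=(f,-g)$ means
$$-(\nabla_\zeta\cdot\nabla_\zeta)u+\nabla_\zeta q=f,\qquad\nabla_\zeta\cdot u+\varepsilon q=g .$$

\head{Lemma 2.1.} {\it $T_G(\zeta)$ is invertible for every $\zeta\in\C\setminus\R$.}

\proof Case 1: $G=\R^{n-1}$. The Fourier transform replaces $\nabla_\zeta$ by $m=(\zeta,i\xi)$, and $|m\cdot m|\ge c(1+|\xi|^2)$. The inverse is given by
\begin{equation}\label{four}
q=\frac1{1+\varepsilon}\Big(g+\frac{m\cdot f}{m\cdot m}\Big),\qquad u=\frac{mq-f}{m\cdot m}.
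\end{equation}

Case 2: $G$ is a half-space. Take the Fourier transform along $\partial G$, with dual variable $\eta\in\R^{n-2}$. We get a problem on the half-line $y>0$ with gradient $(z,\partial_y)$, where $z=(\zeta,i\eta)$. Note that $z\cdot z\notin[0,\infty)$.

Consider this problem for any $z\in\C^{n-1}$ with $z\cdot z\notin[0,\infty)$. Write $-z\cdot z=k^2$ with $\Re k>0$, and put $m=(z,-k)$, so that $m\cdot m=0$. For a solution of the homogeneous equations, taking the divergence gives $q''=k^2q$. Hence the square integrable solutions are
$$q=c\,e^{-ky},\qquad u=\Big(b-\frac{c}{2k}\,y\,m\Big)e^{-ky},\qquad\text{where}\quad m\cdot b+\big(\tfrac12+\varepsilon\big)c=0 .$$
There is exactly one for each boundary value $b\in\C^n$. So the half-line problem is injective. It is also surjective: extend the data to $\R$, solve by \eqref{four}, and correct the boundary value.

The norm of the inverse is continuous in $z$. Rescaling $y$ replaces $(\zeta,i\eta)$ by $(\zeta,i\eta)/\sqrt{1+|\eta|^2}$, which stays in a compact set of admissible $z$. Plancherel's theorem now gives the claim.

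Case 3: $G$ is a plane angle. Write $T=T_G$, and first let $\zeta=\pm i$. The map $v\mapsto\nabla_{-\zeta}\cdot v$ from $H^1_0(G)^3$ to $L^2(G)$ has a bounded right inverse. To see this, cut $G$ into three equal angles and tile them by congruent parallelograms. On each tile, remove the mean of the data by taking for the first component of $v$ a multiple of a fixed bump function, and then apply (P1).

Testing with $(\bar u,-\bar q)$ gives $\|u\|^2_{H^1}\le\|T(\zeta)U\|\,\|U\|$. Testing with $(v,0)$, where $\nabla_{-\zeta}\cdot v=\bar q$, gives $\|q\|_{L^2}\le C(\|u\|_{H^1}+\|T(\zeta)U\|)$. So $T(\pm i)$ are bounded below. They are transposes of each other, hence invertible.

Now fix any non-real $\zeta$. For $\ell>1$, choose a partition of unity $\chi_0,\dots,\chi_3$ on $G$ with gradients $O(1/\ell)$ by dilating a fixed one. We require that $\chi_0$ has bounded support, and that near the support of each other $\chi_j$ the set $G$ coincides with a plane or a half-plane. The commutators of $T(\zeta)$ with the $\chi_j$ have norm $O(1/\ell)$. Apply Cases 1 and 2 to $\chi_jU$ for $j\ge1$, and the estimate for $T(i)$ to $\chi_0U$. For large $\ell$ we obtain
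$$\|U\|\le C\|T(\zeta)U\|+C\|(T(\zeta)-T(i))\chi_0U\| .$$
The operator $(T(\zeta)-T(i))\chi_0$ is compact by Rellich's theorem. So $T(\zeta)$ has closed range and finite-dimensional kernel.

By (P3), the non-real $\zeta$ for which $T(\zeta)$ is not invertible form a discrete set. For $a>0$, the dilation $(u(y),q(y))\mapsto(u(ay),aq(ay))$ shows that $T(\zeta)$ and $T(a\zeta)$ are equivalent. So this discrete set is a union of rays, and therefore empty. \qed

\medskip\noindent
On $X$ and on $X(G)$ we use the norms
$$\|U\|_\lambda^2=(1+|\lambda|^2)\|u\|_{L^2}^2+\|\nabla u\|_{L^2}^2+\|q\|_{L^2}^2 .$$
The dual norms and the resulting operator norms are also written $\|\cdot\|_\lambda$.

\head{Proposition 2.2.} {\it The inverse $\A(\lambda)^{-1}$ is meromorphic in $\C$; we call its poles eigenvalues. Moreover:

\noindent a) For each $\beta>0$, the norm $\|\A(\lambda)^{-1}\|_\lambda$ is bounded for large $\lambda$ with $|\Im\lambda|\ge\beta|\lambda|$.

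\noindent b) For all $\tau>0$ outside a set of finite measure, $\|\A(\lambda)^{-1}\|_\lambda\le\exp(\tau^7)$ on the line $\Re\lambda=\tau$.}

\proof a) Let $|\lambda|\ge1$ and $|\Im\lambda|\ge\beta|\lambda|$. By Lemma 2.1, dilation and compactness in $\lambda/|\lambda|$, we have $\|U\|_\lambda\le C_G\|T_G(\lambda)U\|_\lambda$.

Take a chart at $\theta_0\in\overline\omega$ as in Definition 1.1, with model cone $G$. Write vectors in the orthonormal frame formed by $\theta_0$ and the coordinate directions at $\theta_0$. For $U,V$ supported near $\theta_0$, the forms of $\A(\lambda)$ and $T_G(\lambda)$ differ by at most $(o(1)+C/|\lambda|)\|U\|_\lambda\|V\|_\lambda$, where $o(1)\to0$ as the neighbourhood shrinks. So $\|U\|_\lambda\le C\|\A(\lambda)U\|_\lambda$ for $U$ supported in a small fixed neighbourhood of $\theta_0$ and large $\lambda$.

The commutator of $\A(\lambda)$ with a fixed smooth cutoff has $\|\cdot\|_\lambda$-norm $O(1/|\lambda|)$. A finite partition of unity therefore gives the estimate for all $U\in X$. It also applies to the transpose of $\A(\lambda)$, which is $\A(2-n-\lambda)$. This proves a).

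b) Fix $\lambda_0$ with $\A(\lambda_0)$ invertible and write $\A(\lambda_0)^{-1}\A(\lambda)=I+\mathcal C(\lambda)$. The terms of \eqref{pen} that depend on $\lambda$ are multiples of $\int u\cdot v$, $\int q\,\theta\cdot v$ and $\int\tilde q\,\theta\cdot u$. Each factors through the embedding $H^1_0(\omega)\to L^2(\omega)$ or its transpose. This embedding has singular values $O(j^{-1/(n-1)})$, so it lies in $\mathfrak S_3$.

Thus $\mathcal C$ is a quadratic polynomial with coefficients in $\mathfrak S_3$. By (P4), $d(\lambda)=\det_3(I+\mathcal C(\lambda))$ is entire of order at most $6$, with $d(\lambda_0)=1$. The inverse is meromorphic, and
$$\|\A(\lambda)^{-1}\|_\lambda\le\exp(C(1+|\lambda|^6))/|d(\lambda)| .$$
For $\tau$ outside a set of finite measure, the line $\Re\lambda=\tau$ misses the discs in (P5). For large such $\tau$ this gives the bound when $|\Im\lambda|\le\tau$. Part a) covers the rest of the line. \qed

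\head{Definition 2.3.} Let $\gamma(t)=s_*+e^{i\psi}t$, $t>0$, be a ray in $\Re s>s_0$, with $|\psi|<\pi/2$. An $X$-valued function $U$ on the ray, regarded as a function of $t$ with $DU$ locally square integrable, is a {\it solution along the ray} if
\begin{equation}\label{ray}
\iint\gamma'\big(A\,D_{\gamma'}U+B(\gamma)D_{\gamma'}U+Q(\gamma)(u,u)\big)\cdot D_{\gamma'}V\,d\theta\,dt=0
\end{equation}
for all $V\in Y_0$ with compact support in $t>0$. It is {\it flat} if $e^{Nt}DU\in L^2(\R_+\times\omega)$ for every $N$. We write $L_\psi:Y_\sigma\to Z_\sigma$ for the operator defined by the term with $A$, integrated over all $t\in\R$.

\medskip\noindent
The integral in \eqref{ray} is invariant under increasing bi-Lipschitz changes of the parameter $t$.

\head{Lemma 2.4.} {\it a) If the line $e^{-i\psi}(\sigma+i\R)$ contains no eigenvalue, then $L_\psi:Y_\sigma\to Z_\sigma$ is invertible. The norm of its inverse is at most the supremum of $\|\A(\lambda)^{-1}\|_\lambda$ on that line.

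\noindent b) For $\varphi<\pi/2$ there is a constant $C_0$ such that, for every $|\psi|\le\varphi$, the inverse has norm at most $C_0$ for some $\sigma\in[1,2]$.}

\proof a) Put $\widehat U(z)=\int e^{zt}U(t)\,dt$ for $\Re z=\sigma$. By Plancherel's theorem, $2\pi\|U\|^2_{Y_\sigma}=\int\|\widehat U(z)\|_z^2\,|dz|$. The operator $L_\psi$ becomes multiplication by $e^{i\psi}\A(e^{-i\psi}z)$. The line is not parallel to $\R$, so the supremum is finite by Proposition 2.2 a).

b) For each $\psi$, part a) applies to all but countably many $\sigma$. For fixed $\sigma$, the operator $L_\psi$ is norm continuous in $\psi$. Now use the compactness of $[-\varphi,\varphi]$. \qed

\medskip\noindent
The next proposition takes the place of a single reflection in \cite{Ka}.

\head{Proposition 2.5.} {\it For $\varphi<\pi/2$ there is $\delta>0$ with the following property. Let $U$ be a flat solution along a ray of direction $\psi$, where $|\psi|\le\varphi$. Then for large $R$ there is a bounded holomorphic function
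$$\widetilde U:\{|s|>R,\ |\arg s-\psi|<\delta/6\}\to X$$
which equals $U$ almost everywhere on the far part of the ray. Moreover, $\widetilde U$ is a flat solution along a ray of direction $\psi+\delta/8$ and along a ray of direction $\psi-\delta/8$.}

\proof Take $C_0$ and $\sigma$ from Lemma 2.4 b). Let $0<\delta<\frac12\cos\varphi$, and let $s_*$ be a point far out on the ray. Both are specified below. For $\mu\in\C$ with $|\mu-1|<\delta$, consider the broken line
$$\gamma_\mu(t)=s_*+e^{i\psi}t\quad(t\le0),\qquad\gamma_\mu(t)=s_*+\mu e^{i\psi}t\quad(t\ge0).$$
Define $P_\mu:Y_\sigma\to Z_\sigma$ by the left side of \eqref{ray} with $\gamma=\gamma_\mu$, integrated over $t\in\R$, with $B$ and $Q$ replaced by $0$ for $t\le-1$. For $t>-1$ we have $\Re\gamma_\mu(t)\ge\Re s_*-1$. So $P_\mu(W)$ is holomorphic in $(\mu,W)$.

Put $E_\mu=P_\mu-L_\psi$. Then $E_\mu(0)=0$. By \eqref{Sob} and Lemma 1.5, the Lipschitz constant of $E_\mu$ on the unit ball of $Y_\sigma$ is at most $C(\delta+e^{-\kappa\Re s_*})$, with $C$ independent of $\psi$, $\sigma$ and $U$. We fix $\delta$ with $C_0C\delta\le\frac14$, and we require $C_0Ce^{-\kappa\Re s_*}\le\frac14$.

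\medskip\noindent{\it Step 1: real $\mu$.} Let $\chi$ be a smooth function which is $0$ for $t\le-1$ and $1$ for $t\ge-\frac12$. For real $\mu$, the curve $\gamma_\mu$ is a reparametrization of the given ray, so we may put $U_\mu=\chi\cdot(U\circ\gamma_\mu)$. By \eqref{ray}, the functional $P_\mu(U_\mu)$ vanishes on test functions supported in $t>-\frac12$. On test functions supported in $t<0$ it does not depend on $\mu$. Hence
$$P_\mu(U_\mu)=F:=P_1(U_1),$$
and $F$ vanishes for $t>-\frac12$. Since $U$ is flat, we can move $s_*$ so far out that $\|F\|_{Z_\sigma}\le1/(2C_0)$ and $\|U_\mu\|_{Y_\sigma}\le1$ for all real $\mu$ with $|\mu-1|<\delta$.

\medskip\noindent{\it Step 2: complex $\mu$.} The map $W\mapsto L_\psi^{-1}(F-E_\mu(W))$ sends the closed unit ball of $Y_\sigma$ to itself and has Lipschitz constant at most $\frac12$ there. Its fixed point $W_\mu$ is a uniform limit of iterates, so it is holomorphic in $\mu$. By uniqueness, $W_\mu=U_\mu$ for real $\mu$. Write
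$$W_\mu=\sum_{k\ge0}(\mu-1)^kW^{(k)},\qquad\|W^{(k)}\|_{Y_\sigma}\le\delta^{-k},$$
and put $g(t)=\sum_k(\delta/2)^k\|W^{(k)}(t)\|_X$. Then $\|e^{\sigma t}g\|_{L^2(\R)}\le2$.

\medskip\noindent{\it Step 3: gluing.} For almost every $t>0$, the series $\sum(\mu-1)^kW^{(k)}(t)$ converges for $|\mu-1|<\delta/2$ and is bounded there by $g(t)$. By Fubini's theorem we may also assume that it equals $U(\gamma_\mu(t))$ for almost all real $\mu$ in this range. Each such $t$ therefore gives a holomorphic extension of $U$ to the disc
$$\{s_*+\mu e^{i\psi}t:|\mu-1|<\delta/2\}.$$
If two of these discs meet, their intersection is convex and contains a segment of the ray. So the extensions fit together to a holomorphic function $\widetilde U$.

Every unit interval in $\R_+$ contains such a $t$ with $g(t)\le3$. The corresponding discs cover the far part of the sector $|\arg(s-s_*)-\psi|\le\delta/3$. Hence $\widetilde U$ is bounded there, which gives the first assertion.

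By Lemma P a) and Cauchy's estimate, $\widetilde U$ and its derivative decay faster than every exponential in $|\arg(s-s_*)-\psi|\le\delta/5$. For $\mu=e^{\pm i\delta/8}$ we have $\widetilde U\circ\gamma_\mu=W_\mu$ almost everywhere on $t>0$, and $P_\mu(W_\mu)=F$ vanishes there. So $\widetilde U$ is a flat solution along the far parts of these two rays. \qed

\head{Theorem 2.6.} {\it Let $U$ be a flat solution of \eqref{cyl} and let $\varphi<\pi/2$. Then, for large $R$, the function $U$ has a bounded holomorphic $X$-valued extension to a neighbourhood of $R+S_\varphi$.}

\proof Start from the real axis and apply Proposition 2.5 successively in the directions $\psi_j=j\delta/8$, for $j=0,\pm1,\pm2,\dots$ with $|\psi_j|\le\varphi$. These are finitely many steps. For large $R$ we get bounded holomorphic functions on the sets
$$\Sigma_j=\{|s|>R,\ |\arg s-\psi_j|<\delta/6\}.$$
Two consecutive functions agree on a ray in the connected set $\Sigma_j\cap\Sigma_{j+1}$, hence on all of it. Also $\Sigma_j\cap\Sigma_k\subset\Sigma_l$ for $j<l<k$. So they define one function on $\bigcup\Sigma_j$, and this set contains $2R+S_\varphi$. \qed

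\medskip\noindent
We return to the real axis. Let $U$ come from a solution, and put $W=\chi U=(w,\chi q)$, where now $\chi=0$ for $s\le s_0+1$ and $\chi=1$ for $s\ge s_0+2$. Testing \eqref{cyl} with $\chi V$ gives
$$\langle L_0W,V\rangle=\iint\big(f_0-B\,DW-Q(w,u)\big)\cdot DV\,d\theta\,ds,$$
where $f_0\in L^2$ is supported in $s_0+1\le s\le s_0+2$. By \eqref{start} we have $e^{-s/2}u\in L^4$. Using \eqref{Sob} and $\kappa\le\frac12$, we obtain
\begin{equation}\label{gain}
\|L_0W\|_{Z_{\tau'}}\le C(1+|\tau|)\|W\|_{Y_\tau}+Ce^{C|\tau'|}\qquad\text{for }\tau'\le\tau+\kappa .
\end{equation}

\head{Lemma 2.7.} {\it If $U$ is flat, then $\|DU\|_{L^2((s,\infty)\times\omega)}\le C\exp(-cs^{8/7})$.}

\proof For every large $j$ we can choose $\tau_j\in[j\kappa/2,(j+1)\kappa/2]$ outside the exceptional set of Proposition 2.2 b). The norms $N_j=\|W\|_{Y_{\tau_j}}$ are finite because $U$ is flat. Since $\tau_{j+1}\le\tau_j+\kappa$, Lemma 2.4 a) and \eqref{gain} give
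$$N_{j+1}\le\exp(Cj^7)(1+N_j).$$
Hence $N_j\le\exp(Cj^8)$. For $s\ge s_0+2$ it follows that
$$\|DU\|_{L^2((s,\infty)\times\omega)}\le\exp(Cj^8-j\kappa s/2).$$
Take for $j$ the integer part of a small multiple of $s^{1/7}$. \qed

\head{Theorem 2.8.} {\it If $U$ is flat, then $u\equiv0$ in $\Omega$.}

\proof Choose $\varphi\in(7\pi/16,\pi/2)$, so that $8/7>\pi/(2\varphi)$. By Theorem 2.6 and Lemma 2.7, the function $z\mapsto U(R+z)$ satisfies the assumptions of Lemma P b) on $S_\varphi$. So $u$ vanishes near the vertex. By (P2) it vanishes on the connected set $\Omega$. \qed

\medskip\noindent
We can now prove Theorem B, together with the existence of a leading term.

\head{Theorem 2.9.} {\it Let $(u,p)$ be a solution with $u\not\equiv0$. After subtracting a suitable constant from $p$ if $\varepsilon=0$, there are numbers $a'>a\ge-(n-2)/2$ such that, for large $s$,
\begin{equation}\label{lead}
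U=\sum_{\Re\lambda=a}e^{-\lambda s}\Pi_\lambda(s)+U',\qquad e^{a's}DU'\in L^2 .
\end{equation}
The sum is finite, the $\Pi_\lambda$ are polynomials with coefficients in $X$, and their velocity components are not all zero. Each term corresponds to a solution of \eqref{NS} in $K$ with $\varrho=0$ and $M=0$, whose velocity vanishes on $\partial K$.

In particular, $\int_{\Omega\cap B(0,r)}|u|^2$ is not $O(r^N)$ for every $N$.}

\proof Put $a=\sup\{\sigma:W\in Y_\sigma\}$. By \eqref{start} we have $a\ge-(n-2)/2$, and by Theorem 2.8 we have $a<\infty$.

By Proposition 2.2, each vertical strip contains only finitely many eigenvalues. Choose $\sigma<a<a'\le\sigma+\kappa$ such that all eigenvalues with $\sigma\le\Re\lambda\le a'$ have real part $a$. Then $W\in Y_\sigma$. By \eqref{gain}, $F=L_0W$ lies in $Z_\sigma\cap Z_{a'}$. Let $U'\in Y_{a'}$ be the solution of $L_0U'=F$ given by Lemma 2.4.

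We now use Kondrat'ev's residue argument \cite{Kon}. The functions $W$ and $U'$ are the inverse transforms of $\A(z)^{-1}\widehat F(z)$ along $\Re z=\sigma$ and $\Re z=a'$. Between these lines $\widehat F$ is holomorphic, and its dual norms are uniformly square integrable on vertical lines. Moreover $\|\A(z)^{-1}\|_z$ is bounded there for large $|\Im z|$. So $W-U'$ is, up to sign, the sum of the residues of $e^{-zs}\A(z)^{-1}\widehat F(z)$. Each residue has the form $e^{-\lambda s}\Pi_\lambda(s)$ and is annihilated by $L_0$. The sum is nonzero because $W\notin Y_{a'}$.

Suppose that all its velocity components vanish. Then the corresponding pressure in $K$ is a nonzero constant, so $\varepsilon=0$ and $a=1$. Subtract this constant from $p$. We get a solution with the same velocity and with $a>1$, and for this solution the exceptional case cannot occur.

Finally, the velocity component of the sum in \eqref{lead} is a nonzero exponential polynomial with exponents of real part $a$. Hence $e^{a's}u\notin L^2$, which gives the last assertion. \qed

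\section*{3. Moffatt eddies at semianalytic corners}

Let $n=2$ and $\varepsilon=0$, and identify $\omega$ with $(0,\alpha)$. By Example 1.3 a), every corner in Theorem A is an analytic vertex. The following computation is classical (see \cite{DM,Mo,KMR}); we include it because we need all exponents and not only the first.

\head{Lemma 3.1.} {\it Let $0<\alpha<\alpha_*$ and $\Re\lambda\ge0$. Let $r^\lambda v(\theta)\not\equiv0$ be the velocity of a Stokes flow in $K$ which vanishes on the walls. Then $\lambda$ is a non-real root of
\begin{equation}\label{char}
\sin^2(\lambda\alpha)=\lambda^2\sin^2\alpha .
\end{equation}
Each vertical line contains at most one conjugate pair of non-real roots.}

\proof The stream function $r^{\lambda+1}f(\theta)$ is biharmonic, and $f=f'=0$ at $\theta=0$ and $\theta=\alpha$. Split $f$ into its even and odd parts about the bisector.

For $\lambda\ne0,1$, the function $f$ is a combination of $\cos(\lambda\pm1)\theta$ and $\sin(\lambda\pm1)\theta$, and the boundary conditions give $\sin\lambda\alpha=\pm\lambda\sin\alpha$. For $\lambda=0$ the basis is $\cos\theta,\sin\theta,\theta\cos\theta,\theta\sin\theta$, and the condition is $\sin\alpha=\pm\alpha$. For $\lambda=1$ the basis is $1,\theta,\cos2\theta,\sin2\theta$, and the condition is $\sin\alpha=0$ or $\sin\alpha=\alpha\cos\alpha$. The last two cases are impossible for $0<\alpha<\pi$.

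Put $c=\sin\alpha/\alpha$ and $\lambda\alpha=x+iy$. If $y=0$, then $|\sin x|/x=c$. Since $\alpha<\alpha_*$, this forces $x<\pi$. As $\sin x/x$ is strictly decreasing on $(0,\pi)$, we get $\lambda=1$, which has been excluded. If $y\ne0$, the imaginary part of $\sin(x+iy)=\pm c(x+iy)$ gives $|\cos x|=c|y|/\sinh|y|$. This determines $|y|$ from $x$. \qed

\medskip\noindent
Near the vertex write $u=\nabla^\perp\Psi$, where the stream function $\Psi$ vanishes on the wall $\theta=0$. An {\it eddy} is a Jordan domain with closure in $\Omega$ whose boundary is a periodic orbit of $u$. The following theorem contains Theorem A.

\head{Theorem 3.2.} {\it Let $\Omega\subset\R^2$ have an analytic vertex of angle $\alpha<\alpha_*$. Let $(u,p)$ be a solution with $\varepsilon=0$ and $u\not\equiv0$. Then there are a root $\lambda=a+ib$ of \eqref{char}, with $a\ge0$ and $b>0$, and pairwise disjoint eddies $E_k$, $k\ge k_0$, such that:
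\begin{itemize}
\item[a)] the flow runs around $\partial E_k$ and $\partial E_{k+1}$ in opposite directions;
\item[b)] $ce^{-\pi k/b}\le|x|\le Ce^{-\pi k/b}$ on $E_k$;
\item[c)] $\sup_{E_{k+1}}|\Psi|\big/\sup_{E_k}|\Psi|\to e^{-\pi(a+1)/b}$ as $k\to\infty$.
\end{itemize}}

\proof Consider a term of \eqref{lead} with nonzero velocity component, and let $v$ be the leading coefficient of the velocity component of $\Pi_\lambda$. Then $r^\lambda v$ is a limit of normalized dilates of this term. So it is divergence free with harmonic curl, that is, it is the velocity of a Stokes flow in $K$.

By Lemma 3.1, only one pair $\lambda,\bar\lambda$ of exponents contributes to the velocity, with $\lambda=a+ib$ and $b>0$. The two contributions are conjugate because $u$ is real. Let $m$ be their degree as polynomials in $s$, and put $s_k=\pi k/b$. By \eqref{lead}, for every bounded interval $J$,
$$(-1)^ks_k^{-m}e^{as_k}\,u(s+s_k,\theta)\longrightarrow2\Re\big(e^{-\lambda s}v(\theta)\big)\quad\text{in }H^1(J\times\omega),$$
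and hence also in $L^4$. Moreover $e^{s_k}\Phi(s+s_k,\theta)$ converges in $W^{1,\infty}(J\times\omega)$ to the polar coordinate map. Therefore the functions
$$\Psi_k(s,\theta)=(-1)^ks_k^{-m}e^{(a+1)s_k}\,\Psi(\Phi(s+s_k,\theta)),$$
which vanish for $\theta=0$, converge in $W^{1,4}(J\times\omega)$, and so uniformly, to
$$\Psi_\infty(s,\theta)=\Re\big(e^{-(\lambda+1)s}f(\theta)\big).$$
Here $f\not\equiv0$ is a combination of exponentials with $f(0)=f(\alpha)=0$.

Let $\theta_1<\theta_2$ be consecutive zeros of $f$ in $[0,\alpha]$. Write $f=|f|e^{i\beta}$ between them. The function $\beta$ extends continuously to $[\theta_1,\theta_2]$ because the zeros have finite order. The cell
$$\Gamma=\{(s,\theta):\theta_1<\theta<\theta_2,\ |\beta(\theta)-bs|<\pi/2\}$$
is bounded and simply connected, and its translates by the $s_k$ are pairwise disjoint. The function $\Psi_\infty=e^{-(a+1)s}|f|\cos(\beta-bs)$ is positive in $\Gamma$ and zero on $\partial\Gamma$. Let $H$ be its maximum on $\Gamma$, attained at a point $z_0$.

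For large $k$ we have $|\Psi_k-\Psi_\infty|<H/4$ on $\overline\Gamma$. Transport $\Psi_k$ back to $\Omega$ by $\Phi(\cdot+s_k,\cdot)$. There it is a constant multiple of $\Psi$, so it is smooth by (P2). By Sard's theorem it has a regular value in $(H/4,3H/4)$. The component of the corresponding superlevel set which contains the image of $z_0$ is relatively compact in the image of $\Gamma$. Its outer boundary is a smooth closed level curve on which $u\ne0$, hence a periodic orbit. Let $E_k$ be the Jordan domain that this curve encloses.

Since $\Gamma$ is simply connected, $E_k$ lies in the image of $\Gamma$. This gives the disjointness and b). On $\partial E_k$ the gradient of $(-1)^k\Psi$ points inwards, which gives a). Finally, $E_k$ contains the image of $z_0$, so the supremum of $|\Psi_k|$ over $E_k$ tends to $H$. This gives c), because $s_{k+1}/s_k\to1$. \qed

\medskip\noindent
In \cite{Ka}, quasianalyticity yields definability in an o-minimal structure. Here the exponents are non-real, and it yields the opposite.

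\head{Corollary 3.3.} {\it In the situation of Theorem 3.2, the stagnation set $\{u=0\}$ has infinitely many connected components in every neighbourhood of the vertex. In particular, $u$ is not definable near the vertex in any o-minimal structure.}

\proof Each $E_k$ contains a critical point of $\Psi$, and $\partial E_k$ contains none. A definable set has only finitely many components. \qed

\head{Remark 3.4.}
\begin{itemize}
\item[a)] Theorem 3.2 applies to the two corners opposite the lid of a driven rectangular cavity, for every steady solution at every Reynolds number. With $\varrho=0$ and $M$ a multiple of the identity, it applies to every eigenfunction of the Stokes operator in a curvilinear polygon with semianalytic sides, at each corner of angle in $(0,\alpha_*)$.
\item[b)] The angle $\alpha_*$ cannot be enlarged. For $\alpha_*\le\alpha<\pi$, equation \eqref{char} has a real root $\lambda>1$, and so there is a Stokes flow in $K$ with real stream function $\Psi=r^{\lambda+1}f(\theta)$. An eddy would contain an extremum of $\Psi$ whose value differs from the value on its boundary. At that point $\partial_r\Psi=0$, so $\Psi$ vanishes on the whole ray through it. This ray meets the boundary of the eddy, which is a contradiction.
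\end{itemize}

\end{document}
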